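\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{Positive harmonic functions on $NA$ groups\footnotetext{2020 MS Classification: Primary 31C35; Secondary 60J65, 22E25. {\it Key words and phrases}: minimal Martin boundary, solvable Lie group, exponential functional, survival probability, Poisson kernel.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S=NA$, where $N$ is a simply connected nilpotent Lie group and $A=\R^k$ acts on $N$ diagonally with non-zero real roots. We find all minimal positive eigenfunctions of the Laplacians with drift on $S$, for every rank and every eigenvalue. They are translates of Poisson kernels of spaces $N/H$ or of their renormalized limits. The subgroups $H$ which occur are singled out by linear inequalities in the roots. The proof rests on two-sided estimates of a survival probability governed by iterated exponential functionals of Brownian motion. As an application we obtain the minimal Martin boundary of every homogeneous Einstein manifold of negative scalar curvature.
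\end{abstract}

\section{Introduction}

Brownian motion in a real hyperbolic half-space can be built in two stages. The height is a geometric Brownian motion. Given the height, the horizontal part is a Euclidean Brownian motion whose clock is an {\it exponential functional}. Byczkowski, Ma\l{}ecki and Ryznar \cite{BMR} treated the stopped clock as a Bessel hitting time. They estimated its density and the corresponding {\it survival probability} for every index, including the delicate index zero, and deduced sharp bounds for Poisson kernels by subordination. The same two-stage structure is present on the solvable groups $NA$. These include the symmetric spaces of non-compact type, the bounded homogeneous domains and the geometry Sol. The {\it bounded} harmonic functions on such groups have long been understood \cite{Ra77,DH}, but the {\it positive} ones only in special cases.

Our aim is to describe all positive eigenfunctions on $NA$. As in \cite{BMR}, we condition on the height and study a survival probability. The clock is now replaced by a family of iterated exponential functionals, and the role of the index zero is played by the roots which vanish on the drift.

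Let $N$ be a simply connected nilpotent group of step $q$. Let $A=\R^k$ act on its Lie algebra $\n=\bigoplus_\lambda\n_\lambda$ diagonally, with real roots $\lambda\ne0$. We write the elements of $S=N\rtimes A$ as $g=na$ and put $a(g)=a$. Fix a basis $Y_i\in\n_{\lambda_i}$ of $\n$, viewed as left-invariant vector fields on $N$, and set
$$
L_b=\tfrac12\Delta_a+b\cdot\nabla_a+\tfrac12\sum_i e^{2\lambda_i(a)}Y_i^2,\qquad b\in\R^k.
$$
Since $L_b(e^{-b\cdot a}h)=e^{-b\cdot a}(L_0-|b|^2/2)h$, every eigenvalue problem for $L_b$ reduces to
\begin{equation}\label{eq}
L_0h=\tfrac{\kappa}{2}\,h,\qquad \kappa\in\R.
\end{equation}
A positive solution is {\it minimal} if every smaller positive solution is proportional to it. Each positive solution is, in a unique way, an integral of minimal ones.

Let $\h\subset\n$ be an $A$-invariant subalgebra, $H=\exp\h$, and $\omega\in\R^k$. A vector $z\in\R^k$ is {\it inward} for $\h$ if $\lambda(z)<0$ for all roots $\lambda$ of $\n/\h$. The pair $(\h,\omega)$ is {\it admissible} if inward vectors exist and $\omega$ is a limit of them. For inward $b$ the $L_b$-diffusion has a limit in $N/H$, and the density of this limit is the {\it Poisson kernel} of $N/H$.

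Let $\mathcal U$ be the enveloping algebra of $\n$ and let $\mathcal I$ be the ideal generated by products of $q+1$ elements of $\n$. Let $v_0$ be the class of $1$ in $V=\mathcal U/(\mathcal U\h+\mathcal I)$. Whenever $\n_{\alpha_1}\cdots\n_{\alpha_\ell}v_0\neq0$, $\ell\ge1$, we call the sequence of sums
$$
w_l=\alpha_l+\dots+\alpha_\ell,\qquad l=1,\dots,\ell,
$$
a {\it chain} of $\h$. Deleting from a chain the terms with $w_l(\omega)\ne0$ gives a {\it critical chain}, provided some terms remain. Let $\C(\h,\omega)$ be the cone of continuous paths $\varphi:[0,1]\to\R^k$ such that
\begin{equation}\label{cone}
\sum_{l=1}^{\ell}w_l\big(\varphi(t_l)-\varphi(t_{l-1})\big)\le0
\end{equation}
for all critical chains $(w_1,\dots,w_\ell)$ and all $0=t_0\le\dots\le t_\ell\le1$. An admissible pair is {\it saturated} if $\C(\h',\omega)\ne\C(\h,\omega)$ for every admissible $(\h',\omega)$ with $\h'\subsetneq\h$. Our result is the following.

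\begin{center}
{\bf Minimal positive eigenfunctions on $NA$.}
\end{center}
{\it For each saturated pair $(\h,\omega)$ the normalized Poisson kernels of $N/H$ converge, as the inward drift $b$ tends to $\omega$, to a positive function $u_{\h,\omega}$ on $S$. The minimal positive solutions of \eqref{eq} are exactly the positive multiples of
$$
g\mapsto e^{\omega\cdot a(g)}\,u_{\h,\omega}(n^{-1}g),\qquad |\omega|^2=\kappa,\quad(\h,\omega)\text{ saturated},\quad nH\in N/H.
$$}

If no root vanishes at $\omega$, there are no critical chains, and the only saturated choice is $\h=\bigoplus_{\lambda(\omega)>0}\n_\lambda$. The difficulty lies in the remaining directions, in particular in the case $\kappa=0$. There several subalgebras occur for the same $\omega$, and the kernels may have infinite mass. Comparing two cones is a finite linear programming problem: it suffices to test polygonal paths with at most $q$ edges, at their vertices.

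For symmetric spaces the minimal eigenfunctions were found by Karpelevich \cite{Ka} and Furstenberg \cite{Fu}. For $k=1$ and positive roots they are given by Ancona \cite{An} when $\kappa>0$, and by Damek, Hulanicki and Urban \cite{DHU} when $\kappa=0$. Brofferio, Salvatori and Woess \cite{BSW} treated the groups Sol$(p,q)$. For random walks, \'Elie \cite{El} studied potential kernels at infinity, notably on the affine group, and Raugi \cite{Ra96} obtained integral representations on solvable groups with abelian derived group. For non-abelian $N$ and higher rank, the work known to us outside the symmetric case concerns bounded harmonic functions and estimates of their Poisson kernel; see \cite{DH,PU} and the references there. To our knowledge the classification was open for general $N$, even for $k=1$ with roots of both signs. We do not describe the non-minimal points of the Martin compactification, and we do not treat zero roots or non-diagonal actions.

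Several ideas come from elsewhere. Conditioning on the $A$-component is used on $NA$ groups in \cite{DHU,PU}. The search for symmetries of a minimal function is related to the periods of \cite{El} and to the cocycle arguments of \cite{Sa}. Remez inequalities along orbits are used as in \cite{KM}. Slow growth of the invariant measure of the critical affine recursion goes back to \cite{BBE}. The passage from iterated exponential integrals to sums like \eqref{cone} appears in \cite{BBO}, and our use of survival probabilities resembles the separation lemmas of \cite{La}.

Section 2 contains preliminaries. The main theorem is proved in Section 3, and Section 4 gives applications. The Appendix collects the estimates of sublevel sets and of exponential functionals on which Section 3 relies.

The constants $c,C$ are positive and may change from line to line. They may depend on the group, the subalgebras, the drift, the harmonic function and a fixed radius $R$, but never on $t$, $T$ or $\rho$. We write $f\approx g$ if $cg\le f\le Cg$.

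\section{Preliminaries}

\subsection{The spaces $N/H$}

The identity of $S$ is denoted by $o$. Fix a basis $X_1,\dots,X_d$ of root vectors, with roots $\mu_1,\dots,\mu_d$, such that the ideals $\n^{(j)}=\mathrm{span}(X_j,\dots,X_d)$ refine the lower central series. For any subalgebra $\h$ put $J=\{j:X_j\notin\h+\n^{(j+1)}\}$. The map $x\mapsto\prod_{j\in J}\exp(x_jX_j)H$ identifies $\R^J$ with $M=N/H$. The action of $N$ is polynomial and preserves $dx$ \cite[Section 1.2]{CG}. It is also triangular:
\begin{itemize}
\item $(nx)_j-x_j$ depends only on $n$ and on the $x_i$ with $i<j$;
\item an element of $\exp(cX_j+\n^{(j+1)})$ adds $c$ to $x_j$.
\end{itemize}
We use the maximum norm on $M$, with closed balls $B(y,r)$, and write $B(r)=B(0,r)$ and $B_\rho=B(e^\rho)$.

Suppose now that $\h$ is $A$-invariant. Then $M=S/HA$ and $(ax)_j=e^{\mu_j(a)}x_j$, so $0$ is the only fixed point of $A$. Put $\varrho=\sum_{j\in J}\mu_j$.

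The finite-dimensional space $V$ is an $S$-module and $HA$ fixes $v_0$. The map $\iota(nH)=nv_0$ is polynomial and equivariant. Each $x_j$ has degree at most $q$ with respect to the lower central series, hence is a linear function of $\iota(x)$. We have $V=\R v_0\oplus V_0$, where $V_0=\n V$. By the Poincar\'e--Birkhoff--Witt theorem, the weights of $V_0$ are non-empty sums of the $\mu_j$, $j\in J$. All terms of chains are such weights. Thus for admissible $(\h,\omega)$ and inward $z$ they satisfy $w(\omega)\le0$ and $w(z)<0$.

Let $\|g\|=\|g\|_\h$ be the operator norm of $g$ on $V_0$. Since $\iota(B(1))$ spans $V$,
\begin{equation}\label{norm}
|gx-g0|\le C\|g\|(1+|x|)^C,\qquad \|g\|\le C\Big(1+\sup_{x\in B(1)}|gx|\Big)^C.
\end{equation}
Objects attached to a second subalgebra $\h'$ carry a prime. If $\h'\subset\h$, then $V$ is a quotient of $V'$. Hence $\|g\|\le C\|g\|'$ and $\C(\h',\omega)\subset\C(\h,\omega)$. For $\h=\n$ the space $M$ is a point, $\|g\|=0$, and there are no chains.

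\subsection{The diffusion and its exponential functionals}

Let $\Pp=\Pp^\omega$ be the law of the $L_\omega$-diffusion $g_t$ starting from $o$, and let $(\F_t)$ be its filtration. Then $g_t=n_t\exp\gamma_t$, where
\begin{equation}\label{skew}
\gamma_t=\omega t+\beta_t,\qquad dn_t=n_t\sum_ie^{\lambda_i(\gamma_t)}Y_i\circ dW^i_t,
\end{equation}
and $\beta$, $W$ are independent standard Brownian motions. For integers $t\ge1$ let $\xi_t$ be the supremum of $1+|a|+\log(1+|\log n|)$ over the elements $na=g_{t-1}^{-1}g_s$, $t-1\le s\le t$. These variables are independent, identically distributed and have exponential moments. By \eqref{norm},
\begin{equation}\label{step}
|g_sx-g_t0|\le \|g_t\|\,e^{C\xi_{t+1}},\qquad t\le s\le t+1,\quad x\in B(1).
\end{equation}

For a path $\psi$ put
$$
\Psi_t(\psi)=\max\sum_{l=1}^\ell w_l\big(\psi(t_l)-\psi(t_{l-1})\big),
$$
where the maximum is over all chains and all $0=t_0\le\dots\le t_\ell=t$. Define $\Psi^0_t(\psi)$ in the same way using critical chains only, with $\max\emptyset=-\infty$. We abbreviate $\Psi_t(\gamma)$ to $\Psi_t$. Given $\gamma$, the mean square of $\|g_t\|$ is controlled by iterated exponential functionals, and $\Psi_t$ is their largest exponent (Lemma \ref{trop}).

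\subsection{Representation of positive harmonic functions}

We use the following standard facts \cite[Chapters 4 and 7]{Pi}.

By left invariance, Harnack's inequality $h(gs)\le Ch(g)$ holds for all positive solutions of \eqref{eq}, all $g$, and $s$ in a given compact set. The left-invariant derivatives of $\log h$ are bounded. Hence the Doob transform by $h$ is a conservative diffusion, the {\it $h$-process}, with laws $\Pp^h_g$. Its transition density is positive. So an event invariant under the unit time shift which is almost sure for one starting point is almost sure for all.

There is a unique finite measure $\sigma$ on the minimal solutions normalized at $o$ such that $h=\int h'\sigma(dh')$. Then $h(o)\Pp_o^h=\int\Pp_o^{h'}\sigma(dh')$. There is a measurable function of the path which equals $h'$ almost surely under each $\Pp^{h'}_o$. If $h$ is minimal, every shift-invariant random variable is almost surely equal to a constant independent of the starting point.

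We apply the same terms to a solution of $L_\omega u=0$, by passing to $h=e^{\omega\cdot a}u$. An {\it $(\h,\omega)$-kernel} is a positive function $u$ on $S$ with
\begin{equation}\label{hom}
L_\omega u=0,\qquad u(o)=1,\qquad u(nag)=e^{-\varrho(a)}u(g)\quad(n\in H,\ a\in A).
\end{equation}
For $y=nH$ put $u_y(g)=u(n^{-1}g)$, and define $\nu(dy)=u_y(o)\,dy$. A change of variables shows that the image of $\nu$ under $g$ is
\begin{equation}\label{image}
g\nu(dy)=u_y(g)\,dy .
\end{equation}
Let $\Q=\nu(dy)\Pp^{u_y}_o$, a $\sigma$-finite measure on pairs consisting of a point $y$ and a path. Up to any time $T$ we have
\begin{equation}\label{Q}
\Q(dy,d\,\mathrm{path})=g_T\nu(dy)\,\Pp(d\,\mathrm{path}).
\end{equation}
Equivalently, the path up to time $T$ and the point $g_T^{-1}y$ have joint measure $\Pp\otimes\nu$. Since $\Pp_o^{u_y}$ is a translate of $\Pp^u_{n^{-1}}$, shift-invariant statements pass freely between $\Q$ and the $u$-process. We call $u$ {\it proximal} if, $\Q$-a.e., $g_tx\to y$ uniformly for $x\in B(1)$.

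Kernels exist for every admissible pair. Indeed, let $b$ be inward. By Lemmas \ref{trop} and \ref{path} and by \eqref{step}, $g_t0$ converges $\Pp^b$-a.s. The law $\nu_b$ of the limit is stationary for an elliptic diffusion on $M$, so it has a smooth positive density. The density of $g\nu_b$ at $0$, normalized at $g=o$, is an $(\h,b)$-kernel $u_b$. This is the normalized Poisson kernel of \cite{DH}. By Harnack's inequality the $u_b$ have limit points as $b\to\omega$, and each limit point is an $(\h,\omega)$-kernel.

\begin{lem}\label{limit}
Let $u$ be a minimal $(\h,\omega)$-kernel and let $\h'$ be an $A$-invariant subalgebra. If $g_t0$ converges in $N/H'$, $\Q$-a.e., then $\h\subset\h'$.
\end{lem}
\begin{proof}
For the $u$-process the limit is a constant independent of the starting point. Translation by $HA$ preserves the $u$-process, so $HA$ fixes this constant. Being fixed by $A$, it equals $0$. Hence $H\subset H'$.
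\end{proof}

\section{Minimal positive eigenfunctions}

For $R\ge1$ define the survival time
$$
\zeta=\zeta_R=\min\{t\in\N:\ g_tB(1)\not\subset B(R)\}.
$$

\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] For every saturated pair there is exactly one $(\h,\omega)$-kernel $u_{\h,\omega}$. It is the locally uniform limit of $u_b$ as the inward vector $b$ tends to $\omega$.
\item[(ii)] The minimal positive solutions of \eqref{eq} are exactly the positive multiples of $e^{\omega\cdot a(g)}u_{\h,\omega}(n^{-1}g)$, where $|\omega|^2=\kappa$, the pair $(\h,\omega)$ is saturated and $nH\in N/H$. Different triples $(\omega,\h,nH)$ give non-proportional functions.
\item[(iii)] For every sufficiently large $R$ the measure $\nu$ of $u_{\h,\omega}$ satisfies
$$
\nu(B(r))\approx\frac1{\Pp^\omega(\zeta_R>\log^2r)},\qquad r\ge2 .
$$
\end{enumerate}
\end{thm}

The theorem is derived at the end of this section from Propositions \ref{reduce} and \ref{surv} and Lemmas \ref{crude} and \ref{unique}--\ref{compare}. We first show that a minimal function has a large group of symmetries.

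\begin{prop}\label{reduce}
After a left translation and normalization, every minimal solution $h$ of \eqref{eq} equals $e^{\omega\cdot a}u$, where $|\omega|^2=\kappa$, the pair $(\h,\omega)$ is admissible and $u$ is a proximal $(\h,\omega)$-kernel. The group of all $s\in S$ for which $h(s^{-1}\cdot)$ is proportional to $h$ is then $HA$.
\end{prop}

\begin{proof}
{\it Step 1.} Let $G$ be this closed group and $G_0$ its identity component. Write $h(s^{-1}g)=\chi(s)h(g)$ for $s\in G$. Since no root is zero, conjugation by $A$ shows that the left-invariant distance from $o$ to $n^m$ is $O(\log m)$ for each $n\in N$. Harnack's inequality then gives $\chi=1$ on $G\cap N$.

Thus $\chi$ and the modular functions of $G_0$ and $S$, restricted to $G_0$, factor through the vector space $a(G_0)$. We may therefore choose $\omega$ so that $h(s^{-1})e^{\omega\cdot a(s)}$ is a rho-function for the pair $(S,G_0)$ \cite[Section 2.6]{Fo}. The associated Radon measure $\nu$ on $S/G_0$ satisfies
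\begin{equation}\label{rho}
e^{\omega\cdot a(g)}g\nu(dy)=h_y(g)\,\nu(dy),\qquad h_y(g)=\frac{h(s^{-1}g)}{h(s^{-1})},\quad y=sG_0 .
\end{equation}
By Harnack's inequality, $s\nu\approx\nu$ for $s$ in compact sets.

Let $K$ be a closed coordinate ball around the base point on which $y\mapsto h_y$ is injective. It exists because $S/G_0$ covers $S/G$. Choose $y$ according to the normalized restriction of $\nu$ to $K$, and run the $h_y$-process from $o$. Given $\F_t$, the law of $y$ is the normalized restriction of $g_t\nu$ to $K$. The functions $h_y$ are minimal and distinct, so $y$ is determined by the whole path. By martingale convergence, almost surely $y$ is an interior point of $K$ and
\begin{equation}\label{conc}
\frac{g_t\nu(B(y,\delta))}{g_t\nu(K)}\to1\qquad\text{for all small }\delta>0 .
\end{equation}

{\it Step 2.} We claim that $a(G_0)=A$. The group $H=G_0\cap N$ is connected, since $G_0/H$ is simply connected. If $A_1$ is a complement of $a(G_0)$, the map $(a,x)\mapsto ax$ identifies $A_1\times N/H$ with $S/G_0$.

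Suppose that $A_1$ contains a vector $Z$ of norm one. For $g\in nA$, the element $g\exp(cZ)g^{-1}$ maps $(a,x)$ to
$$
\big(a+cZ,\ \exp(-cZ)\,\tilde n\exp(cZ)\,\tilde n^{-1}x\big),\qquad \tilde n=a^{-1}na .
$$
As functions of $c$, these coordinates are linear or are real exponential sums with exponents in a fixed finite set. The first coordinate moves with unit speed. Lemma \ref{spread} therefore gives
$$
g\nu(B(y,\delta))\le C(\delta/r)^\alpha\, g\nu(B(y,r)),\qquad\delta<r\le1,
$$
for all $g$. This contradicts \eqref{conc}.

{\it Step 3.} The Lie algebra of $G_0$ thus contains an element whose $A$-component $Z$ is annihilated by no root. Solving successively modulo the ideals $\n^{(j)}$, we see that this element is conjugate to $Z$ under $N$. After translating $h$, the Lie algebra of $G_0$ contains $Z$. It then splits along the kernel and the image of $\mathrm{ad}\,Z$. Hence $G_0=HA$, with $H$ invariant under $A$.

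If $n\in G\cap N$, then $n$ normalizes $HA$. So $A$ fixes $n^{-1}0\in M$, and $n\in H$. Therefore $G=HA$, and \eqref{conc} holds with any ball $K\subset M$. By \eqref{rho}, the function $u=e^{-\omega\cdot a}h/h(o)$ has the homogeneity required in \eqref{hom}.

{\it Step 4.} For $j\in J$, the element $g_t\exp(cX_j)g_t^{-1}$ adds $ce^{\mu_j(\gamma_t)}$ to $x_j$. Lemma \ref{spread} and \eqref{conc} give $\mu_j(\gamma_t)\to-\infty$. In particular inward vectors exist. Now Lemma \ref{spread2} and \eqref{conc} give $g_tx\to y$ uniformly on $B(1)$.

Put $U_t=g_t^{-1}K$ and take $r$ with $B(y,r)\subset K$. Let $s=\exp(cX)$, where $|c|\le1$ and $X$ is a basis vector of $\n$ or of $A$. By Lemma \ref{spread},
$$
\nu(U_t\setminus s^{-1}U_t)\le g_t\nu\big(K\setminus B(y,\delta)\big)+C(\delta/r)^\alpha\nu(U_t).
$$
Hence $\nu(U_t\setminus s^{-1}U_t)=o(\nu(U_t))$. Since $s\nu\approx\nu$, this property is stable under products. So it holds for all $s\in S$, and $\nu(s^{-1}U_t)/\nu(U_t)\to1$.

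The function $F(g)=e^{\omega\cdot a(g)}g\nu(K)$ solves \eqref{eq}, and we have shown that
$$
F(g_ts)/F(g_t)\to e^{\omega\cdot a(s)},\qquad s\in S .
$$
By Harnack's inequality and elliptic regularity, the convergence is locally uniform together with derivatives. Thus $e^{\omega\cdot a}$ is a solution, which means $|\omega|^2=\kappa$.

Finally, with $y$ random as in Step 1, the path is the $F$-process. The drift $\nabla_a\log F(g_t)$ of $\gamma_t$ tends to $\omega$, so $\gamma_t/t\to\omega$. As $\gamma_t$ is eventually inward, $(\h,\omega)$ is admissible.
\end{proof}

From now on $(\h,\omega)$ is admissible, $u$ is an $(\h,\omega)$-kernel and $m(\rho)=\nu(B_\rho)$.

\begin{lem}\label{crude}
\begin{enumerate}
\item[(a)] $m(2\rho)\le Cm(\rho)$ for $\rho\ge1$.
\item[(b)] $\Q(\Gamma,|y|\le R)\le Ct^C\,\Pp(\Gamma)^{1/2}$ for integers $t\ge1$ and $\Gamma\in\F_t$.
\item[(c)] Fix $\eta>0$ and an $A$-invariant $\h'\ne\n$. Then $\Q$-a.e., for all large integers $t$ and all $s,s'\le t$,
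$$
\xi_t\le\log^2t,\qquad|\beta_s-\beta_{s'}|\le\eta|s-s'|+\log^2t,\qquad\big|\log\|g_t\|'-\Psi'_t\big|\le\log^2t .
$$
In particular $\gamma_t/t\to\omega$.
\item[(d)] $\sup_{t\in\N}\|g_t\|<\infty$, $\Q$-a.e.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho$ be large and $T=\lceil\rho^2\rceil$. By Lemma \ref{steer} and \eqref{norm}, $g_TB_{2\rho}\subset B_\rho$ with probability at least $c$. Hence $m(\rho)=\E\,\nu(g_T^{-1}B_\rho)\ge c\,m(2\rho)$, which is (a).

So $m$ grows at most polynomially. Since $g_t^{-1}B(R)\subset B_{C(\xi_1+\dots+\xi_t)}$, we get $\E[(g_t\nu(B(R)))^2]\le Ct^C$. Now \eqref{Q} and the Schwarz inequality give (b).

Each inequality in (c) fails with $\Pp$-probability at most $Ct^Ce^{-c\log^2t}$; for the last one we use Lemma \ref{trop}. So (c) follows from (b) and the Borel--Cantelli lemma.

For (d), fix $R_0$ and let $R\to\infty$. By Lemma \ref{spread2} and \eqref{Q}, with constants independent of $R$,
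$$
\Q(\zeta_R<\infty,|y|\le R_0)=\E\big[g_\zeta\nu(B(R_0));\zeta<\infty\big]\le C(R_0/R)^\alpha\,\nu(B(R)).
$$
The right-hand side tends to $0$ by (a). It remains to use \eqref{norm}.
\end{proof}

The next result is the survival estimate. It also shows that $\Q$ is controlled by the free process conditioned to survive. Put
$$
\tau_\rho=\min\{t\in\N:g_tB_\rho\subset B(R+1)\},\qquad p(\rho)=\Pp(\tau_\rho<\infty).
$$
We use the letter $T$ for powers of $2$ in the rest of this section.

\begin{prop}\label{surv}
Let $u$ be proximal, and let $R$ be so large that $\Q(\zeta=\infty)>0$. Then
\begin{equation}\label{survival}
\Pp(\zeta>T)\approx p(\sqrt T)\approx1/m(\sqrt T).
\end{equation}
For $\Gamma\in\F_T$ we have
\begin{equation}\label{dom}
\Q(\Gamma,\zeta=\infty)\le C\big(m(\sqrt T)\,\Pp(\Gamma,\zeta>T)\big)^{1/2}+Ce^{-c\sqrt T}.
\end{equation}
Moreover, $\E[\,|\beta_T|^2;\zeta>T]\le CT/m(\sqrt T)$.
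\end{prop}

\begin{proof}
The function $p$ is positive and non-increasing. The argument for Lemma \ref{crude}(a), applied after the time $\tau_\rho$, gives $p(2\rho)\ge c\,p(\rho)$. Fix $d_0\ge1$ such that both $m(\rho')/m(\rho)$ and $p(\rho)/p(\rho')$ are at most $C(\rho'/\rho)^{d_0}$ for $1\le\rho\le\rho'$. By \eqref{Q} at the time $\tau_\rho$,
\begin{equation}\label{mp}
m(\rho)\,p(\rho)\le\nu(B(R+1)).
\end{equation}

{\it Step 1.} We prove that
\begin{equation}\label{sp}
\Pp(\zeta>T)\le Cp(\sqrt T).
\end{equation}
Divide $(T/2,T]$ into blocks of length $\lceil\rho^2\rceil$, with $\rho$ large. Call a block good if the increment $g$ of the process over it satisfies $\|g\|\le e^{-C_1\rho}$. By Lemma \ref{steer}, blocks are good independently, with probability at least $c=c(C_1)$.

Suppose that $\zeta>T$ and some block is good. At its beginning $\|g_t\|\le C$. At its end $|g_t0|\le R$ and $\|g_t\|\le Ce^{-C_1\rho}$. For $C_1$ large, \eqref{norm} then gives $\tau_\rho<\infty$. Taking $\rho=\eps\sqrt T$ we obtain, for large $T$,
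$$
\Pp(\zeta>T)\le p(\eps\sqrt T)+(1-c)^{1/(4\eps^2)}\,\Pp(\zeta>T/2).
$$
Divide by $p(\sqrt T)$ and fix $\eps$ small. The ratio $\Pp(\zeta>T)/p(\sqrt T)$ is then at most a constant plus half of its value at $T/2$. This proves \eqref{sp}.

{\it Step 2.} For integers $t$ let
$$
D(t)=\log(2+t)+\max_{s\in\N,\ 1\le s\le t}(|\beta_s|+\xi_s).
$$
We have $D(2^{l+1})\le D(2^l)+\Delta_l$, where $\Delta_l$ is independent of $\F_{2^l}$ and has $L^{2d_0}$-norm at most $C2^{l/2}$. By \eqref{sp}, for $2^l<T$ the norm of $\Delta_l\mathbf 1_{\{\zeta>T\}}$ is at most
$$
C2^{l/2}p(2^{l/2})^{1/(2d_0)}\le C2^{l/2}(T/2^l)^{1/4}\,p(\sqrt T)^{1/(2d_0)}.
$$
The term $D(1)$ is estimated in the same way. Summing over $l$, we get
\begin{equation}\label{mom}
\E\big[(1+D(T)/\sqrt T)^{2d_0};\zeta>T\big]\le Cp(\sqrt T).
\end{equation}

{\it Step 3.} Let $\eps_0$ be the constant of Lemma \ref{back}. For $t>T$, the event
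$$
D(t)>D(T)+\sqrt T+\eps_0(t-T)
$$
belongs to $\F_t$ and has $\Pp$-probability at most $Cte^{-c(\sqrt T+t-T)}$. On $\{\zeta=\infty\}$ we have $|y|\le R$, by proximality. By Lemma \ref{crude}(b), the union of these events meets $\{\zeta=\infty\}$ in a set of $\Q$-measure at most $Ce^{-c\sqrt T}$.

On the rest of $\{\zeta=\infty\}$, Lemma \ref{back} gives $g_T^{-1}y\in B_{C(D(T)+\sqrt T)}$. By \eqref{Q}, the Schwarz inequality and \eqref{mom},
\begin{align*}
\Q(\Gamma,\zeta=\infty)&\le\E\big[m\big(C(D(T)+\sqrt T)\big);\Gamma,\zeta>T\big]+Ce^{-c\sqrt T}\\
&\le Cm(\sqrt T)\,p(\sqrt T)^{1/2}\,\Pp(\Gamma,\zeta>T)^{1/2}+Ce^{-c\sqrt T}.
\end{align*}
Together with \eqref{mp}, this is \eqref{dom}. Taking for $\Gamma$ the whole space gives $m(\sqrt T)\Pp(\zeta>T)\ge c$. With \eqref{mp} and \eqref{sp} this proves \eqref{survival}. The last claim follows from \eqref{mom}.
\end{proof}

\begin{lem}\label{unique}
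There is at most one minimal proximal $(\h,\omega)$-kernel.
\end{lem}

\begin{proof}
We may assume $\h\ne\n$. Let $u_1,u_2$ be two such kernels, and take $R$ large enough for both. Put $F_i(g)=g\nu_i(B(R+1))$. On $\{\tau_\rho<\infty\}$ we have $F_i(g_{\tau_\rho})\ge m_i(\rho)\ge c/p(\rho)$, by \eqref{survival}. Since $(F_1\wedge F_2)(g_t)$ is a supermartingale, for each $t$
$$
c\le\E\big[(F_1\wedge F_2)(g_{\tau_\rho});\tau_\rho<\infty\big]\le\E\big[(F_1\wedge F_2)(g_t)\big]+\E\big[F_1(g_t);\tau_\rho\le t\big].
$$
The last term tends to $0$ as $\rho\to\infty$. So $\E[(F_1\wedge F_2)(g_t)]\ge c$ for all $t$.

The path measures $\Q_i(\,\cdot\,,|y|\le R+1)$ have densities $F_i(g_t)$ on $\F_t$. Hence they are not mutually singular. A path determines its minimal function, so $u_2$ is proportional to $u_1(n^{-1}\cdot)$ for some $n\in N$. The limits of $g_t0$ for these two processes are $0$ and $n0$. Thus $n\in H$ and $u_1=u_2$.
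\end{proof}

The next lemma upgrades boundedness to convergence.

\begin{lem}\label{dich}
Let $u$ be proximal and let $(\h',\omega)$ be admissible, $\h'\ne\n$. Put $Z_T=\max\{\Psi'_t:t\in\N,\ T/2\le t\le T\}$. Then, for $R$ as in Proposition \ref{surv},
\begin{equation}\label{anti}
\Q(|Z_T|\le x,\zeta=\infty)\le C(x/\sqrt T)^{1/2}+Ce^{-c\sqrt T}.
\end{equation}
Moreover, $\Q$-a.e.\ on $\{\sup_{t\in\N}\|g_t\|'<\infty\}$, we have $\Psi'_t\le-t^{1/4}$ for large integers $t$, and $g_t0$ converges in $M'$.
\end{lem}

\begin{proof}
Let $z$ be a unit inward vector for $\h'$. On $[0,T]$ write
$$
\beta_t=\tilde\beta_t+\vartheta\,z\,(t-T/4)_+/\sqrt T,\qquad\vartheta=\tfrac43\,z\cdot(\beta_T-\beta_{T/4})/\sqrt T .
$$
The Gaussian variable $\vartheta$ is independent of $\tilde\beta$ and $\F_{T/4}$. All terms of chains are negative at $z$. So $Z_T$ decreases in $\vartheta$ with slope at most $-c\sqrt T$, and
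$$
\Pp(|Z_T|\le x\mid\F_{T/4})\le Cx/\sqrt T .
$$
Now \eqref{survival} and \eqref{dom} give \eqref{anti}.

Take $x=T^{1/4}$ and apply the Borel--Cantelli lemma along powers of $2$. As $R$ is arbitrary, $|Z_T|>T^{1/4}$ eventually, $\Q$-a.e. If $\|g_t\|'$ is bounded, Lemma \ref{crude}(c) gives $Z_T\le C+\log^2T$. Therefore $Z_T<-T^{1/4}$ eventually. The convergence follows from Lemma \ref{crude}(c) and \eqref{step}.
\end{proof}

\begin{lem}\label{nec}
If there is a minimal proximal $(\h,\omega)$-kernel, then $(\h,\omega)$ is saturated.
\end{lem}

\begin{proof}
Let $\h'\subset\h$, with $(\h',\omega)$ admissible and $\C(\h',\omega)=\C(\h,\omega)$. Let $z$ be inward for $\h'$, hence also for $\h$. By Lemma \ref{dich} applied to $\h$, and by Lemmas \ref{crude}(c) and \ref{path}, there is $\Q$-a.e.\ a finite $C_1$ such that
$$
\Psi^0_t(\beta)\le C_1-t^{1/4}/2\qquad\text{for all real }t\ge0 .
$$
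For $\h=\n$ this is trivial.

Consider the path which first runs along the segment from $0$ to $C_2z$ and then has the increments of $\beta_t-\eps t^{1/4}z$. Every term of a chain of $\h$ or $\h'$ satisfies $-C\le w(z)\le-c$. So for $\eps$ small and $C_2$ large, this path satisfies the inequalities \eqref{cone} of $\h$ on every bounded interval. These inequalities do not depend on the parametrization. Hence the path satisfies those of $\h'$ as well.

Including the initial segment in the first interval, we obtain
$$
(\Psi^0_t)'(\beta)\le CC_2-c\eps t^{1/4},
$$
where the prime again refers to $\h'$. Lemmas \ref{path} and \ref{crude}(c) now give $\|g_t\|'\le\exp(-ct^{1/4})$ for large integers $t$. By \eqref{step}, $g_t0$ converges in $M'$. Lemma \ref{limit} yields $\h'=\h$.
\end{proof}

For the converse we need to know that a strictly smaller cone forces strictly faster growth.

\begin{lem}\label{compare}
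Let $\h'\subset\h$, with both pairs admissible and $\C(\h',\omega)\ne\C(\h,\omega)$. Let $u$ be any $(\h,\omega)$-kernel and let $u'$ be a proximal $(\h',\omega)$-kernel. Then $m(\rho)/m'(\rho)\to0$ as $\rho\to\infty$.
\end{lem}

\begin{proof}
Put $\Phi_T=\sup_{t\le T}(\Psi_t^0)'(\beta)$. As in the preceding proof, $\Phi_\infty<\infty$ and $Z_T\to-\infty$, $\Q'$-a.e. Choose $R$ and $K_0$ so that $\Q'(\zeta'=\infty,\Phi_\infty\le K_0)>0$, and define
$$
\Gamma_T=\big\{\zeta'>T,\ \Phi_T\le K_0,\ |\beta_T|\le K_1\sqrt T,\ \|g_T\|'\le e^{-\eps\sqrt T}\big\}.
$$
On $\{\zeta'=\infty\}$, the third condition fails on a set of $\Q'$-measure at most $C/K_1+o(1)$, by Proposition \ref{surv}. The fourth fails on a set of measure at most $C\sqrt\eps+o(1)$, by \eqref{anti} and Lemma \ref{crude}(c). We can thus fix $K_1$ and $\eps$ so that $\Q'(\Gamma_T,\zeta'=\infty)\ge c$ for large $T$. By \eqref{dom},
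$$
\Pp(\Gamma_T)\ge c/m'(\sqrt T).
$$
By \eqref{norm}, there are $\eps_1>0$ and $R_1$ such that $g_TB_{\eps_1\sqrt T}\subset B(R_1)$ in $M$ on $\Gamma_T$.

Take $\varphi\in\C(\h,\omega)\setminus\C(\h',\omega)$ with $\varphi(0)=0$, and apply Lemma \ref{steer} to the increments after the time $T$. We obtain $\eps_2>0$ and an event $\Gamma_T^*$, independent of $\F_T$ and of probability at least $c$, on which
$$
g_T^{-1}g_{2T}B_{\eps_2\sqrt T}\subset B_{\eps_1\sqrt T},\qquad\sup_{t\le T}\big|\beta_{T+t}-\beta_T-\sqrt T\varphi(t/T)\big|\le\sqrt T .
$$
The path $\varphi$ violates an inequality \eqref{cone} of $\h'$ at some times $t_l$. Evaluate the same sum for $\beta$ at the times $0$ and $T(1+t_l)$, $l\ge1$. If $\varphi$ has been replaced beforehand by a sufficiently large multiple, we find that $\Phi_{2T}>K_0$ on $\Gamma_T\cap\Gamma_T^*$, for large $T$.

So the events $\Gamma_T\cap\Gamma^*_T$ are disjoint as $T$ runs through large powers of $2$. By \eqref{Q},
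$$
\nu(B(R_1))\ge\sum_T\Q\big(\Gamma_T\cap\Gamma_T^*,|y|\le R_1\big)\ge c\sum_T\frac{m(\eps_2\sqrt T)}{m'(\sqrt T)} .
$$
The terms of the series tend to zero, and Lemma \ref{crude}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{reduce} and Lemma \ref{nec}, every minimal solution comes from a translate of a kernel of a saturated pair with $|\omega|^2=\kappa$.

Conversely, let $(\h,\omega)$ be saturated and let $u$ be any $(\h,\omega)$-kernel. Write $u=\int f\,\sigma(df)$, with $f$ minimal for $L_\omega$. By Lemma \ref{crude}, for $\sigma$-a.e.\ $f$ the $f$-process satisfies $\gamma_t/t\to\omega$ and $\sup_{t\in\N}\|g_t\|_\h<\infty$.

By Proposition \ref{reduce}, such an $f$ is proportional to $u'(n_0^{-1}\cdot)$, where $n_0\in N$ and $u'$ is a minimal proximal $(\h',\omega)$-kernel. The drift is $\omega$ because it equals the limit of $\gamma_t/t$. Lemma \ref{dich}, applied to $u'$, shows that $g_t0$ converges in $M$. By Lemma \ref{limit}, $\h'\subset\h$.

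We show that $\h'=\h$ for $\sigma$-a.e.\ $f$. For compact $\mathcal K\subset N$ and $z\in\R^k$ put
$$
I_\rho(f)=\int_{\mathcal K}f\big(n^{-1}\exp(\rho z)\big)\,dn .
$$
By \eqref{image} and Lemma \ref{crude}(a), $I_\rho(u)\le Cm(\rho)$. Fatou's lemma gives
$$
\liminf_{\rho\to\infty}I_\rho(f)/m(\rho)<\infty
$$
for $\sigma$-a.e.\ $f$, simultaneously for rational $z$ and for $\mathcal K$ in a fixed exhaustion of $N$. On the other hand, if $z$ is inward for $\h'$ and $\mathcal K$ is large, then
$$
I_\rho(f)\ge c\,\nu'\big(\exp(-\rho z)B(1)\big)\ge c\,m'(\rho).
$$
By Lemma \ref{compare} the two cones coincide. Since $(\h,\omega)$ is saturated, $\h'=\h$.

Consequently a minimal proximal $(\h,\omega)$-kernel $u^*$ exists, and it is unique by Lemma \ref{unique}. Moreover, $u=\int_Mu^*_y\,\tilde\sigma(dy)$ for a unique Radon measure $\tilde\sigma$ on $M$. Both $u$ and $u^*$ satisfy \eqref{hom}, so uniqueness of $\tilde\sigma$ makes it $A$-invariant. For inward $z$ and any $R$,
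$$
\tilde\sigma(B(R))=\tilde\sigma\big(\exp(\rho z)B(R)\big)\to\tilde\sigma(\{0\}),\qquad\rho\to\infty .
$$
Hence $u=u^*$.

This proves the uniqueness in (i), and with it the convergence of $u_b$. It also proves the minimality in (ii). Part (iii) follows from \eqref{survival}.

Finally, a function in (ii) determines $\omega$ as the limit of $\gamma_t/t$. It also determines its symmetry group $nHAn^{-1}$. As in Step 3 of Proposition \ref{reduce}, this group determines $\h$ and $nH$.
\end{proof}

\section{Applications}

\subsection{Homogeneous Einstein manifolds}

A connected homogeneous Einstein manifold of negative scalar curvature is isometric to a simply connected Einstein solvmanifold \cite{BL1,BL2}. By \cite{Lau,He} it is then isometric to one of Iwasawa type. This is a group $NA$ with a left-invariant metric, where $A$ is abelian, is orthogonal to $N$, and acts on $\n$ by symmetric operators, one of which is positive definite. Choose the $Y_i$ orthonormal. The Laplace--Beltrami operator is then $\Delta=2L_b$, with $b=-\frac12\sum_i\lambda_i$, and Theorem \ref{main} gives the following.

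\begin{thm}
On a connected homogeneous Einstein manifold of negative scalar curvature, the minimal positive solutions of $\Delta f=\Lambda f$ are the positive multiples of
$$
e^{(\omega-b)\cdot a(g)}\,u_{\h,\omega}(n^{-1}g),
$$
where $|\omega|^2=|b|^2+\Lambda$, the pair $(\h,\omega)$ is saturated and $nH\in N/H$.
\end{thm}

\subsection{Abelian $N$}

For $N=\R^d$ the list of saturated pairs is short. A convex cone is called pointed if it contains no line; we allow the cone $\{0\}$.

\begin{thm}
Let $N$ be abelian. The saturated pairs $(\h,\omega)$ correspond bijectively to the pointed cones $\Sigma$ generated by sets of roots vanishing at $\omega$. The subalgebra attached to $\Sigma$ is
$$
\h=\bigoplus\{\n_\lambda:\ \lambda(\omega)\ge0,\ \lambda\notin\Sigma\}.
$$
\end{thm}

\begin{proof}
Here $q=1$, and the chains are the single roots of $\n/\h$. A pair is admissible exactly when these roots are non-positive at $\omega$ and those vanishing at $\omega$ generate a pointed cone $\Sigma$. The set $\C(\h,\omega)$ consists of the paths with $\lambda(\varphi(t)-\varphi(0))\le0$ for all $\lambda\in\Sigma$ and all $t$. By duality it determines $\Sigma$. The displayed subalgebra is the smallest admissible one with the given $\Sigma$.
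\end{proof}

In this case the kernels are obtained by subordination, as in \cite{BMR}. Taking $X_j=Y_j$, we get from \eqref{skew}, for inward $b$,
$$
\frac{\nu_b(dx)}{dx}=\E^b\prod_{j\in J}\frac{e^{-x_j^2/2A_j}}{\sqrt{2\pi A_j}},\qquad A_j=\int_0^\infty e^{2\mu_j(\gamma_s)}ds .
$$
By Lamperti's relation, each $A_j$ is a multiple of the hitting time of $0$ by a Bessel process.

\subsection{Rank one}

Let $k=1$ and $\kappa=0$, and normalize paths by $\varphi(0)=0$. If all roots are positive, every proper $\h$ has the cone $\{\varphi\le0\}$. So only $\h=0$ and $\h=\n$ are saturated, in agreement with \cite{DHU}.

Roots of both signs produce more. Let $\n$ be the Heisenberg algebra, $[X,Y]=Z$, with roots $2,-1,1$. The admissible subalgebras are
$$
\n,\qquad\langle X,Z\rangle,\qquad\langle Y,Z\rangle,\qquad\langle Y\rangle .
$$
The cones of the first three are all paths, $\{\varphi\ge0\}$ and $\{\varphi\le0\}$. For $\langle Y\rangle$ we have $YXv_0=-Zv_0\ne0$. This adds the constraint $2\varphi(t)\le\varphi(s)$ for $s\le t$. Thus all four subalgebras are saturated, and the minimal Martin boundary is the union of a point, two lines and a plane.

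\begin{rem}
The subalgebras $\langle Y,Z\rangle$ and $\langle Y\rangle$ have the same inward vectors. So linear paths are not sufficient in the definition of saturation.
\end{rem}

\section{Appendix}

\subsection{Sublevel sets along orbits}

Call a function of $c$ {\it simple} if it is a polynomial of bounded degree, or a real exponential sum with exponents in a fixed finite set. The inequalities of Remez and of Tur\'an--Nazarov \cite{Na} give $C,\alpha>0$ such that
\begin{equation}\label{remez}
\big|\{c\in I:|f(c)|\le\delta\sup\nolimits_I|f|\}\big|\le C\delta^\alpha|I|
\end{equation}
for every non-zero simple $f$, every interval $I\subset[-2,2]$ and every $\delta>0$. The same holds for vectors of simple functions with the maximum norm.

\begin{lem}\label{spread}
Let a flow $b(c)$ act on a space with a $\sigma$-finite measure $\nu$, and suppose that $b(c)\nu\approx\nu$ for $|c|\le2$. Let $f$ be a vector-valued function such that the components of $c\mapsto f(b(c)x)$ are simple for each $x$. Then for $0<\delta<r$
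$$
\nu\Big\{x:|f(x)|\le\delta,\ \sup_{|c|\le1}|f(b(c)x)|\ge r\Big\}\le C(\delta/r)^\alpha\,\nu\{|f|<r\},
$$
with $C$ independent of $f$, $\delta$ and $r$.
\end{lem}

In the applications $f(x)$ is the difference of the coordinates of $gx$ and $y$.

\begin{proof}
Let $E$ be the set on the left. Suppose that $b(c)x\in E$ for some $|c|\le1$. Then each component of $\{c\in[-2,2]:|f(b(c)x)|<r\}$ has an endpoint at which $|f|=r$. Applying \eqref{remez} on these components, we get
$$
\big|\{|c|\le1:b(c)x\in E\}\big|\le C(\delta/r)^\alpha\,\big|\{|c|\le2:|f(b(c)x)|<r\}\big| .
$$
For other $x$ this is trivial. Now integrate with respect to $\nu(dx)$.
\end{proof}

\begin{lem}\label{spread2}
Suppose that $\h$ has an inward vector. Let $\nu$ be a Radon measure on $M$ with $s\nu\approx\nu$ for $s$ in compact subsets of $S$. If $\sup_{x\in B(1)}|gx-y|\ge r$, then
$$
g\nu(B(y,\delta))\le C(\delta/r)^\alpha\,g\nu(B(y,r)),\qquad0<\delta\le r,
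$$
with $C$ independent of $g$, $y$, $\delta$ and $r$.
\end{lem}

\begin{proof}
Choose $n$ in a fixed compact subset of $N$ with $|gn0-y|\ge r$. Put $b(c)=n\exp(cz)n^{-1}$, with $z$ inward. For every $x$, the function $c\mapsto gb(c)x-y$ is an exponential sum whose constant term is $gn0-y$. By equivalence of norms in finite dimension, its supremum on $[-1,1]$ is at least $c_1r$, for some $c_1\in(0,1)$. If $\delta<c_1r$, apply Lemma \ref{spread} with $c_1r$ in place of $r$. Otherwise the claim is trivial.
\end{proof}

\subsection{Estimates of the exponential functionals}

\begin{lem}\label{trop}
Let $\h\neq\n$ be $A$-invariant. For integers $t\ge1$ and $x>0$,
$$
\Pp\big(\,|\log\|g_t\|-\Psi_t|>x\big)\le Ct^Ce^{-cx}.
$$
\end{lem}

\begin{proof}
Condition on $\gamma$ and put $Y_i(s)=e^{\lambda_i(\gamma_s)}Y_i$, acting on $V$. Let $b_\ell$ be the maximum of
$$
|Y_{i_1}(t_1)\cdots Y_{i_\ell}(t_\ell)v_0|
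$$
over all indices and all $0\le t_1\le\dots\le t_\ell=t$. Then $b_\ell=0$ for $\ell>q$. Summation by parts shows that $\max_\ell b_\ell\approx e^{\Psi_t}$.

The space $V_0$ is spanned by the vectors $v=Y_{j_1}\cdots Y_{j_r}v_0$, $r\ge1$. For these, $g_tv=n_tY_{j_1}(t)\cdots Y_{j_r}(t)v_0$. Let $U_{s,s'}$ be the time-ordered exponential of $\frac12\sum_iY_i(\cdot)^2$ over $[s,s']$. Iterating \eqref{skew} in It\^o form gives a finite Wiener chaos expansion of $g_tv$ in $W$, with kernels
\begin{equation}\label{chaos}
U_{0,t_1}Y_{i_1}(t_1)U_{t_1,t_2}\cdots Y_{i_l}(t_l)U_{t_l,t}\,Y_{j_1}(t)\cdots Y_{j_r}(t)v_0 .
\end{equation}
Put $\sigma_t^2=\E[\|g_t\|^2\mid\gamma]$. The It\^o isometry gives $\sigma_t\le Ct^Ce^{\Psi_t}$.

For the lower bound, let $\Omega$ be one plus the largest oscillation of $\gamma$ on a unit subinterval of $[0,t]$. Put $\Theta=(te^\Omega)^{C_1}$, and choose $\ell$ maximizing $\Theta^\ell b_\ell$. Then $b_\ell\ge c\,\Theta^{-q}e^{\Psi_t}$, and $b_{\ell'}\le b_\ell/\Theta$ for $\ell'>\ell$.

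Take indices and times realizing $b_\ell$, and consider the kernel \eqref{chaos} of order $\ell-1$ for $v=Y_{i_\ell}v_0$. Let its times vary within distance one of the optimal ones; such ordered tuples have measure at least $c$. The term obtained by replacing each $U$ with the identity has norm at least $e^{-C\Omega}b_\ell$. All other terms contain longer products and contribute at most $Ct^Cb_\ell/\Theta$. For $C_1$ large we conclude that
$$
\sigma_t\ge(te^\Omega)^{-C}e^{\Psi_t}.
$$

The squared Hilbert--Schmidt norm of $g_t$ on $V_0$ is a Gaussian polynomial of degree at most $2q$. The Carbery--Wright inequality \cite{CW} gives $\Pp(\|g_t\|\le\delta\sigma_t\mid\gamma)\le C\delta^{1/q}$. Chebyshev's inequality gives $\Pp(\|g_t\|\ge\sigma_t/\delta\mid\gamma)\le\delta^2$. Since $\Pp(\Omega>x)\le Cte^{-x}$, the lemma follows.
\end{proof}

In the remaining lemmas the pair $(\h,\omega)$ is admissible.

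\begin{lem}\label{path}
We always have $\Psi^0_t(\beta)\le\Psi_t$. There is $\eta>0$ such that, if $|\beta_s-\beta_{s'}|\le\eta|s-s'|+\Delta$ on $[0,t]$, then
$$
\Psi_t\le\max\{\Psi^0_t(\beta),-\eta t\}+C\Delta .
$$
\end{lem}

\begin{proof}
For the first claim, give the non-critical terms intervals of length zero.

For the second, note that a non-critical term with an interval of length $s$ contributes at most $-cs+C(\eta s+\Delta)$. Reassigning this interval to the nearest critical term changes the critical sum by at most $C(\eta s+\Delta)$. For small $\eta$ the terms linear in $s$ have a negative sum. If the chain has no critical term, the total is at most $-\eta t+C\Delta$.
\end{proof}

\begin{lem}\label{steer}
Let $\varphi\in\C(\h,\omega)$, $\varphi(0)=0$, and $\eps>0$. There is $c>0$ such that for all large integers $T$, with probability at least $c$,
$$
\sup_{t\le T}|\beta_t-\sqrt T\varphi(t/T)|\le\sqrt T,\qquad|g_T0|\le e^{\eps\sqrt T},\qquad\|g_T\|\le e^{\eps\sqrt T}.
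$$
For a suitable $\varphi$ depending on $\eps$, the last bound can be replaced by $\|g_T\|\le e^{-\sqrt T/\eps}$.
\end{lem}

\begin{proof}
Let $\delta\in(0,1)$. By scaling, the event $\sup_{t\le T}|\beta_t-\sqrt T\varphi(t/T)|\le\delta\sqrt T$ has a positive probability independent of $T$. On this event, uniform continuity of $\varphi$ shows that Lemma \ref{path} applies for large $T$, with $\Delta=3\delta\sqrt T$. Hence $\Psi_t\le C\delta\sqrt T$ for $t\le T$.

With probability tending to one, $\xi_t\le\delta\sqrt T$ and $\log\|g_t\|\le\Psi_t+\delta\sqrt T$ for all integers $1\le t\le T$, by Lemma \ref{trop}. Summing \eqref{step} and taking $\delta$ small proves the first claim.

For the second, take $\varphi(t)=Ktz$, with $z$ inward and $K$ large. Lemma \ref{path} then gives $\Psi_T\le(-cK+C\delta)\sqrt T$ for large $T$.
\end{proof}

The last lemma uses the function $D$ from the proof of Proposition \ref{surv}.

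\begin{lem}\label{back}
There is $\eps_0>0$ with the following property. Suppose that $|g_t0|\le R$ and $D(t)\le D_0+\eps_0(t-T)_+$ for all $t\in\N$, and that $g_t0\to y$. Then $|g_T^{-1}y|\le e^{CD_0}$.
\end{lem}

\begin{proof}
Put $\bar D(t)=D_0+\eps_0(t-T)_+$. Fix an integer $T'>T$ and let $x(t)=g_t^{-1}g_{T'}0$ for integers $0\le t\le T'$. Then $|x(0)|\le R$ and $x(T')=0$. By triangularity,
$$
e^{\mu_j(\gamma_{t-1})}x_j(t-1)=e^{\mu_j(\gamma_t)}x_j(t)+e^{\mu_j(\gamma_{t-1})}e_j(t),
$$
where
$$
|e_j(t)|\le e^{C\xi_t}\Big(1+\max_{i<j}|x_i(t)|\Big)^C .
$$

We prove by induction on $j\in J$ that $|x_j(t)|\le e^{C\bar D(t)}$. The induction hypothesis gives $|e_j(t)|\le e^{C\bar D(t)}$.

If $\mu_j(\omega)=0$, we sum the recursion from $0$ to $t$. This yields $|x_j(t)|\le(R+t)e^{C\bar D(t)}$, which suffices because $\bar D(t)\ge\log(2+t)$.

If $\mu_j(\omega)<0$, we sum it from $t$ to $T'$. For $\eps_0$ small enough,
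$$
|x_j(t)|\le C\sum_{s>t}e^{\mu_j(\omega)(s-t)+C\bar D(s)}\le Ce^{C\bar D(t)} .
$$

The constants do not depend on $T'$. It remains to put $t=T$ and let $T'\to\infty$.
\end{proof}

\end{document}
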